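\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}

\title{Unitary Duals of Volume-Preserving Diffeomorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

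\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension at least two with a volume form and abelian fundamental group, for instance a torus. We classify the irreducible unitary representations of the connected group of volume-preserving diffeomorphisms of $M$ that are continuous in the mean square topology, and prove that this topological group is of type~I. The parameters are a cohomology class, a quadratic form, a square summable family of flat line bundles, and a collection of partitions. We also show that the type~I property fails whenever the fundamental group is not virtually abelian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The problem of classifying the irreducible unitary representations of diffeomorphism groups dates from the 1970s. Many examples come from configurations of particles, possibly twisted by a local system \cite{VGG,GMS}. The difficulty is to prove that a list of examples is complete.

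For volume-preserving diffeomorphisms, a natural topology is given by the mean square displacement of the particles of the fluid. On a cube of dimension at least three it is the topology of Arnold's kinetic energy metric \cite{Shnirelman}. When the manifold is simply connected, the completed group is the group of all measure-preserving transformations, whose representations were classified by Neretin \cite{Neretin,NeretinBook}. In the presence of a fundamental group, Ismagilov \cite{Ismagilov} related representations that are locally continuous in measure to those of a semidirect product. To our knowledge, the unitary dual for the mean square topology has not been determined for any manifold with nonzero first Betti number. We determine it for every closed manifold with abelian fundamental group. This includes periodic fluids in all dimensions $\geq 2$.

\subsection{Main Result}
Let $M$ be a closed connected Riemannian manifold of dimension at least two, with a volume form $\mu$ of total mass one. Suppose $\Gamma=\pi_1(M)$ is abelian. A volume-preserving isotopy of $M$ starting at the identity lifts to the universal cover $\tM$. Let $G$ be the group of endpoints of these lifts. It is a central extension, by a subgroup of $\Gamma$, of the identity component of the volume-preserving diffeomorphism group. For $g\in G$ the function $x\mapsto d(x,gx)$ descends to $M$. Write $|g|_2$ for its $L^2$-norm. A unitary representation $\pi$ of $G$ is \emph{continuous} if $\pi(g_k)\to1$ strongly whenever $|g_k|_2\to0$.

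Let $T=\Hom(\Gamma,U(1))$ be the group of flat line bundles on $M$. Fix a finite generating set of $\Gamma$ and put $|\theta|^2=\sum_\gamma|1-\theta(\gamma)|^2$, summing over the generators. A \emph{parameter} is a triple $\omega=(\alpha,q,m)$, where
\begin{enumerate}
\item $\alpha\in H^1(M,\R)$;
\item $q$ is a positive semidefinite quadratic form on $H_1(M,\R)$;
\item $m:T\setminus\{1\}\to\Z_{\geq0}$ satisfies $\sum_\theta m(\theta)|\theta|^2<\infty$.
\end{enumerate}
Let $S_\omega=\prod_\theta S_{m(\theta)}$, a compact product of symmetric groups, and let $K$ be the group of measure-preserving transformations of $(M,\mu)$. In Section~\ref{SS:Functor} we define a functor between categories of continuous unitary representations,
\[
F_\omega:\Rep(K\times S_\omega)\to\Rep(G),\qquad F_\omega(N)=\bigl(L^2(\Omega_\omega)\otimes N\bigr)^{S_\omega}.
\]
The probability space $\Omega_\omega$ carries $m(\theta)$ independent random points for each $\theta$, together with a Gaussian field of covariance $q$.

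\begin{theorem*}
Each $F_\omega$ is fully faithful, and every continuous factor representation of $G$ is in the essential image of exactly one $F_\omega$. Hence $G$ is of type~I, and its irreducible continuous unitary representations are in bijection with the triples $(\omega,\lambda,\nu)$ in which $\omega$ is a parameter, $\lambda$ is a partition, and $\nu$ assigns to each $\theta$ a partition of $m(\theta)$, only finitely many of which have more than one row.
\end{theorem*}

The proof restricts a representation to $K$, where Neretin's theorem applies, and recovers the remaining structure from multilinear vectors. This kind of passage from trivial to general coefficients is used for wreath product algebras in \cite{GK}. The use of lowest types and of weak limits of group elements belongs to Olshanski's semigroup method \cite{Olshanski,NeretinBook}. The parameters $\omega$ are the analogues for $T$ of Kallenberg's parameters for processes with exchangeable increments \cite{Kallenberg}.

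Since $K$ is not locally compact, Mackey's theory does not apply. Two results take its place. Theorem~\ref{T:Imprimitivity} is an imprimitivity theorem for the action of $K$ on $\Omega_\omega$. Proposition~\ref{P:State} shows that every continuous nonsingular action of $K$ has an absolutely continuous invariant probability measure.

\subsection{Future Directions}
By Example~\ref{Ex:NotTypeI}, the group $G$ is not of type~I unless $\pi_1(M)$ is virtually abelian. We do not treat fundamental groups that are virtually abelian but not abelian, although we expect type~I to hold for them. We also make no claim about representations that are continuous only for a finer topology, such as the $C^\infty$ topology.

\section{Preliminaries}

\subsection{Notation and Conventions}
Hilbert spaces are separable, and representations are unitary. Until Section~\ref{SS:Sharpness}, the group $\Gamma$ is abelian and written additively. Put $V=\Hom(\Gamma,\R)=H^1(M,\R)$. The map $v\mapsto e^{\ii v}$ from $V$ to $T$ covers the identity component. Fix a continuous map $\ell:T\to V$ with $\ell(1)=0$ and $\theta=e^{\ii\ell(\theta)}$ for all $\theta$ near $1$.

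Choose a bounded Borel fundamental domain $X\subset\tM$, so that $\tM=X\times\Gamma$. As measure spaces, we identify $M$, $X$ and $[0,1)$. Give $K=\Aut(X,\mu)$ its usual weak topology. Let $\fS_n\subset K$ be the group permuting the $2^n$ dyadic intervals of level $n$ by translations. The union $\fS$ of these groups is dense in $K$. Let $K_n\subset K$ be the subgroup preserving each interval of level $n$.

Write $\cD$ for the space of real dyadic step functions and $\cD_0$ for the subspace of functions of mean zero. The Rademacher function $e_n(x)=(-1)^{\lfloor2^nx\rfloor}$ is fixed by $\fS_j$ for $j<n$.

\subsection{The Measurable Wreath Product}
Let $W$ be the group of measure-preserving transformations $w$ of $\tM$ that commute with $\Gamma$ and have finite displacement $|w|_\infty=\operatorname{ess\,sup}d(x,wx)$. Then $G\subset W$ and
\[
W=A\rtimes K,
\]
where $A$ is the group of measurable maps $f:X\to\Gamma$ taking finitely many values. The element $w=fg$ acts by $(x,\gamma)\mapsto(gx,\gamma+f(gx))$. Write $\bar f=\int f\,d\mu\in\Gamma\otimes\R$. The map $fg\mapsto\bar f$ is a homomorphism, called the mass flow.

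Say that $w_k\to w$ \emph{boundedly} if $\sup_k|w_k|_\infty<\infty$ and $|w_kw^{-1}|_2\to0$. Given the first condition, the second is equivalent to strong convergence of the induced operators on $L^2(\tM)$. Thus bounded convergence respects products and inverses. In coordinates, it means that the $f_k$ take values in one finite set, $f_k\to f$ in measure, and $g_k\to g$.

We use two known facts. The endpoints of compactly supported volume-preserving isotopies of an open cube of dimension $\geq2$ are dense, for convergence in measure, among its measure-preserving transformations \cite{BG}. Every element of $K$ is a product of three involutions \cite{Ryzhikov}.

\begin{lemma}\label{L:Approximation}
For each $R$ there is an $R'$ such that every $w\in W$ with $|w|_\infty\leq R$ is a bounded limit of elements of $G$ of displacement at most $R'$.
\end{lemma}

\begin{proof}
Call a subset of $W$ \emph{good} if a single $R'$ works for all its elements. A finite product or finite union of good sets is good. Cover $M$ by finitely many open cubes $B$, each relatively compact in a volume-preserving chart. Let $W_B$ be the group of measure-preserving transformations of $B$, lifted to every sheet over $B$. Each $W_B$ is good.

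Suppose $U,U'\subset\tM$ are disjoint, their union injects into $M$, and $\psi:U\to U'$ is a measure-preserving bijection. The associated \emph{swap} acts by $\psi$ on $U$, by $\psi^{-1}$ on $U'$, equivariantly on their translates, and trivially elsewhere. We claim that the swaps of displacement at most $R$ form a good set.

We may take $U\subset X$. Choose $\delta$ so that each ball of radius $3\delta$ in $\tM$ lies in a sheet over some $B$. Let $c>0$ be a lower bound for the measures of the $\delta$-balls, and fix an integer $L\geq R/\delta+2$. After cutting $U$ into a bounded number of pieces, we may assume that $U$ and $U'$ lie in $\delta$-balls and have measure at most $c/(L+1)$. Join the centers of these balls by $L$ steps of length at most $\delta$. In the successive $\delta$-balls there is room for sets $U=U_0,U_1,\dots,U_L=U'$ of equal measure with disjoint images in $M$. Factor $\psi$ through bijections $U_j\to U_{j+1}$. The swap is then a product of $2L-1$ swaps of consecutive sets, each lying in some $W_B$. This proves the claim.

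Involutions in $K$ are swaps, so $K$ is good. If $U,U'\subset X$ have equal measure and $\gamma\in\Gamma$, then $\gamma(1_U-1_{U'})$ is a product of two swaps of displacement bounded in terms of $\gamma$.

Next consider $f\in A$ with $\bar f=0$ and values in a given finite set. Decompose $\Gamma$ into cyclic groups with generators $\gamma_a$, and write $f=\sum\gamma_au_a$ with $u_a$ integer valued and uniformly bounded. We can arrange that $\int u_a=0$. This is automatic if $\gamma_a$ has infinite order. If it has order $k$, take $0\leq u_a<k$ and subtract $k$ on a set of suitable measure. Now write $u_a=\sum_j1_{U_j}-\sum_j1_{U'_j}$ with boundedly many terms. Replace the $U_j$ by consecutive arcs of the same measures on the circle $X=\R/\Z$, starting at $0$, and do the same with the $U'_j$. The two sums then cancel. Hence $f$ is a sum of boundedly many elements $\gamma_a(1_U-1_{U'})$, and these $f$ form a good set.

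Finally, let $Y$ be a divergence-free vector field and $\beta$ a closed one-form with primitive $b$ on $\tM$. If $w$ is the lifted time-one map of $Y$, its mass flow pairs with $\beta$ to give
\[
\int_X(b\circ w-b)\,d\mu=\int_M\beta\wedge\iota_Y\mu.
\]
By Poincar\'e duality, any bounded set of mass flows is therefore realized by elements of $G$ of bounded displacement. This reduces the lemma to the case $\bar f=0$.
\end{proof}

\begin{proposition}\label{P:Extension}
Every continuous representation $\pi$ of $G$ extends uniquely to a representation of $W$ that takes bounded convergence to strong convergence. Intertwining operators for $G$ also intertwine $W$.
\end{proposition}

\begin{proof}
If $g_k\to w$ boundedly, then $g_k^{-1}g_j\to1$ boundedly as $j,k\to\infty$. So $\pi(g_k)$ has a strong limit, which depends only on $w$. These limits are multiplicative, and hence unitary. Continuity follows from Lemma~\ref{L:Approximation} by a diagonal argument. The remaining assertions follow by taking limits.
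\end{proof}

\subsection{Tensor Representations}
Let $E\subset L^2(X)$ be the subspace of functions of mean zero. For a partition $\lambda$ of $d\geq0$, let $E^\lambda\subset E^{\otimes d}$ be the value of the corresponding Schur functor.

\begin{theorem}[Neretin {\cite{Neretin}, \cite[Chapter VIII]{NeretinBook}}]\label{T:Neretin}
The $E^\lambda$ are irreducible and pairwise inequivalent representations of $K$. Every continuous unitary representation of $K$ is a direct sum of copies of them.
\end{theorem}

For a continuous representation $H$ of $K$, write $H_d$ for the sum of the components with $|\lambda|=d$, and call it the part of \emph{degree} $d$. Let $p_n$ be the operator of averaging over the intervals of level $n$. It is a weak limit of elements of $K_n$. Therefore the projection onto the $K_n$-fixed vectors of $E^{\otimes d}$ is $p_n^{\otimes d}$.

\begin{lemma}\label{L:Degree}
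A vector $u$ lies in $H_0\oplus\dots\oplus H_d$ if and only if $(1-g_0)\cdots(1-g_d)u=0$ for all $g_0,\dots,g_d\in\fS$ with disjoint supports.
\end{lemma}

\begin{proof}
Let $j\leq d$. Partition $X^j$ according to which of the supports contain which coordinates. The pieces are preserved by the $g_i$, and on each piece some $g_i$ acts trivially. So the product vanishes on $L^2(X^j)\supset E^{\otimes j}$.

Conversely, the vectors killed by all these products form a closed subspace stable under $\fS$, hence under $K$. It suffices to show that this subspace contains no $E^\lambda$ with $|\lambda|=j>d$. Choose $j$ disjoint transpositions $g_0,\dots,g_{j-1}$ of dyadic intervals. Let $\varphi_i$ be the difference of the indicator functions of the intervals exchanged by $g_i$. The permutations of $\varphi_0\otimes\dots\otimes\varphi_{j-1}$ span a regular representation of $S_j$. This span meets $E^\lambda$ nontrivially, and every $g_i$ acts on it by $-1$.
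\end{proof}

For a set partition $P$ of $\{1,\dots,r\}$, put
\[
\Pi_P(y_1,\dots,y_r)=\prod_{B\in P}\int\prod_{i\in B}y_i\,d\mu.
\]
A \emph{test tuple} for $P$ is built as follows. Choose disjoint dyadic intervals $J_B$ for $B\in P$. If $B=\{i\}$, let $y_i=1_{J_B}$. If $|B|\geq2$, let all but one of the $y_i$ with $i\in B$ be distinct functions $1_{J_B}e_n$ with $n$ large, and let the last be their product. For this tuple $t$,
\begin{equation}\label{E:Test}
\Pi_{P'}(t)=\delta_{P,P'}\prod_{B\in P}\mu(J_B).
\end{equation}

\begin{lemma}\label{L:Forms}
Let $\Phi$ be a complex-valued, $\R$-multilinear, $\fS$-invariant form, each of whose arguments ranges over $\cD$ or $\cD_0$. Then $\Phi=\sum_Pc_P\Pi_P$ uniquely, where $P$ runs over the partitions in which no argument from $\cD_0$ forms a block by itself.
\end{lemma}

\begin{proof}
Extend $\Phi$ to $\cD^r$ by subtracting means where necessary. On functions of level $n$, the $\fS_n$-invariant forms are spanned by the $\Pi_P$, since orbits of tuples of intervals are determined by their coincidences. For large $n$, \eqref{E:Test} shows that the coefficients do not depend on $n$. The excluded $\Pi_P$ vanish on the original domain. The test tuples for the others lie in that domain, which gives uniqueness.
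\end{proof}

\subsection{The Functor $F_\omega$}\label{SS:Functor}
Fix a parameter $\omega=(\alpha,q,m)$. List each $\theta$ exactly $m(\theta)$ times to obtain a finite or countable family $(\theta_i)_{i\in I}$. Write $q=v_1^2+\dots+v_s^2$ with $v_1,\dots,v_s\in V$ linearly independent. Let $\Omega=\Omega_\omega$ be the probability space generated by the following independent objects:
\begin{itemize}
\item uniformly distributed points $x_i\in X$, for $i\in I$;
\item centered Gaussian processes $\eta_1,\dots,\eta_s$, indexed by real $h\in E$, with $\EE[\eta_a(h)\eta_a(h')]=\int hh'\,d\mu$.
\end{itemize}
The group $K$ acts on $L^\infty(\Omega)$ by $g\cdot y(x_i)=(gy)(x_i)$ and $g\cdot\eta_a(h)=\eta_a(gh)$, preserving expectations. The group $S_\omega$ permutes those $x_i$ that have equal $\theta_i$, and commutes with $K$. The chaos decomposition gives
\begin{equation}\label{E:Chaos}
L^2(\Omega)=\bigotimes_{i\in I}(\C1\oplus E)\otimes\bigoplus_{j\geq0}\operatorname{Sym}^j(E^{\oplus s}).
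\end{equation}
So $L^2(\Omega)$ is the sum of $\C1$ and of subrepresentations of the $E^{\otimes j}$ with $j\geq1$. In particular, $K$ acts continuously and ergodically.

For $f\in A$, define a random variable of modulus one by
\begin{equation}\label{E:Xi}
\xi(f)=\exp\Bigl(\ii\langle\alpha,\bar f\rangle+\ii\sum_a\eta_a\bigl(\langle v_a,f-\bar f\rangle\bigr)\Bigr)\prod_{i\in I}\theta_i(f(x_i))\,e^{-\ii\langle\ell(\theta_i),\bar f\rangle}.
\end{equation}
All but finitely many factors equal $\exp\ii\langle\ell(\theta_i),f(x_i)-\bar f\rangle$. Their exponents are independent and centered, with summable variances, so the product converges almost surely. We have $\xi(f+f')=\xi(f)\xi(f')$ and $g\cdot\xi(f)=\xi(gf)$. Put
\begin{equation}\label{E:Chi}
\chi_\omega(f)=\EE\,\xi(f)=\exp\Bigl(\ii\langle\alpha,\bar f\rangle-\frac12\int q(f-\bar f)\,d\mu\Bigr)\prod_{i\in I}\Bigl(e^{-\ii\langle\ell(\theta_i),\bar f\rangle}\int\theta_i(f)\,d\mu\Bigr).
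\end{equation}

\begin{definition}
For a continuous representation $N$ of $K\times S_\omega$, let $F_\omega(N)=(L^2(\Omega)\otimes N)^{S_\omega}$. The group $K$ acts diagonally, and $f\in A$ acts by multiplication by $\xi(f)$. On morphisms, $F_\omega(t)=1\otimes t$.
\end{definition}

This is a representation of $W$, and it is continuous in the mean square topology. Indeed, suppose $|f_kg_k|_2\to0$. Then $g_k\to1$ and $f_k\to0$ in measure. Since $X$ is bounded, the word length of $f_k$ satisfies
\[
\int|f_k|^2\,d\mu\leq C\bigl(\mu\{f_k\neq0\}+|f_kg_k|_2^2\bigr)\longrightarrow0.
\]
The variances in \eqref{E:Xi} therefore have sum tending to zero, and $\xi(f_k)\to1$ in probability.

\begin{lemma}\label{L:Generate}
The $\xi(f)$ generate the von Neumann algebra $L^\infty(\Omega)^{S_\omega}$. The function $\chi_\omega$ determines $\omega$.
\end{lemma}

\begin{proof}
Each $\xi(f)$ is $S_\omega$-invariant, as one sees by grouping the factors with equal $\theta_i$. Let $Z(t)\in T$ be the random character $\gamma\mapsto\xi(\gamma1_{[0,t)})$. Then
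\[
Z(t)=\exp\Bigl(\ii t\alpha+\ii\sum_aB_a(t)v_a\Bigr)\prod_i\theta_i^{\,1[x_i<t]}e^{-\ii t\ell(\theta_i)},
\]
where the $B_a(t)=\eta_a(1_{[0,t)}-t)$ are Brownian bridges. A subsequence of the partial products converges uniformly in $t$ almost surely. On $[0,1/2]$ this follows from Doob's inequality for the martingales $(1[x_i<t]-t)/(1-t)$, and the other half of the interval is symmetric.

Thus $Z$ has one-sided limits, and its jumps are exactly the $\theta_i$, occurring at the times $x_i$. Its values at dyadic times determine the unordered sets $\{x_i:\theta_i=\theta\}$, and hence the product above. Dividing by the product leaves a continuous path in $T$, whose lift to $V$ is $t\alpha+\sum B_a(t)v_a$. This determines $\alpha$ and the $\eta_a$. The unordered sets and the $\eta_a$ generate $L^\infty(\Omega)^{S_\omega}$.

Finally, $\chi_\omega$ determines the law of $Z$. The jumps give $m$, and the mean and covariance of the lifted path give $\alpha$ and $q$.
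\end{proof}

\subsection{Examples}
If $\omega=(0,0,0)$, then $F_\omega(E^\lambda)=E^\lambda$. Changing $\alpha$ tensors a representation with a character of the mass flow.

Suppose $q=0$, the set $I$ is finite, and $\alpha=\sum_i\ell(\theta_i)$. The representation labelled by $(\omega,\lambda,\nu)$ is then
\[
E^\lambda\otimes\bigotimes_\theta L^2(M,\theta)^{\nu(\theta)},
\]
where $L^2(M,\theta)$ is the space of sections of the flat bundle $\theta$. These are finite particle representations of the kind constructed in \cite{VGG,GMS}.

When $m=0$, $q\neq0$ and $N=\C$, we obtain a Fock representation attached to a cocycle, as in Araki's construction \cite{Araki}. When $I$ is infinite, there are infinitely many particles, and their flat bundles accumulate at the trivial one.

\section{The Classification}

We first describe the representations of $K$ that are covariant over $\Omega$. This gives full faithfulness. We then show that every factor representation of $G$ lives over one of the spaces $\Omega_\omega/S_\omega$.

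\subsection{Key Imprimitivity Result}
A \emph{covariant representation} is a Hilbert space $H$ with a normal unital representation of $L^\infty(\Omega)$ and a continuous representation of $K$, such that $gFg^{-1}=g\cdot F$. For $u,v\in H$, define $D(u,v)\in L^1(\Omega)$ by
\[
\langle Fu,v\rangle=\EE[F\,D(u,v)]\qquad(F\in L^\infty(\Omega)).
\]
The map $D$ is sesquilinear and $K$-equivariant, and $2|D(u,v)|\leq D(u,u)+D(v,v)$.

\begin{lemma}\label{L:Moments}
Let $u\in H_d$ be fixed by some $K_n$. Then $\EE[D(u,u)\mid\eta]$ is a polynomial of degree at most $2d$ in finitely many of the $\eta_a(h)$. Moreover,
\[
\|\eta_{a_1}(h_1)\cdots\eta_{a_k}(h_k)u\|\leq C_{d,k}\,\|h_1\|_2\cdots\|h_k\|_2\,\|u\|,
\]
with a constant independent of $n$.
\end{lemma}

\begin{proof}
The conditional expectation is $K_n$-invariant. By \eqref{E:Chaos}, applied to its truncations, it is a function $p(y)$ of the Gaussian vector $y=(\eta_a(1_J-2^{-n}))_{a,J}$, where $J$ runs over the intervals of level $n$. The vector $y$ has a positive density on the subspace $\sum_Jy_J=0$.

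The tensor $u\otimes\bar u$ has degree $2d$. By Lemma~\ref{L:Degree} and sesquilinearity, $p(y)$ is killed by $(1-g_0)\cdots(1-g_{2d})$ whenever the $g_i\in\fS$ have disjoint supports. Let $g_i$ exchange two very short intervals $U_i\subset J_i$ and $U'_i\subset J'_i$, where $J_i\neq J'_i$ have level $n$. Then $g_i$ adds $z_i=(\eta_a(1_{U'_i}-1_{U_i}))_a$ to $y_{J_i}$ and subtracts it from $y_{J'_i}$. The joint law of $(y,z_0,\dots,z_{2d})$ is a nondegenerate Gaussian. Hence the corresponding difference of $p$ of order $2d+1$ vanishes for almost all $y,z_0,\dots,z_{2d}$. The available directions span the domain of $p$. So all distributional derivatives of $p$ of order $2d+1$ vanish, and $p$ is a polynomial of degree at most $2d$.

On Gaussian polynomials of bounded degree the $L^1$- and $L^2$-norms are equivalent, uniformly in the number of variables \cite[Chapter 5]{Janson}. Thus $\|p\|_2\leq C_d\|p\|_1=C_d\|u\|^2$. The estimate follows from H\"older's inequality.
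\end{proof}

\begin{theorem}\label{T:Imprimitivity}
The functor $N\mapsto L^2(\Omega)\otimes N$ is an equivalence from continuous representations of $K$ to covariant representations.
\end{theorem}

\begin{proof}
Suppose $N=N_d$. By \eqref{E:Chaos}, the lowest degree occurring in $L^2(\Omega)\otimes N$ is $d$, and the part of that degree is $1\otimes N$. This part generates the whole space over $L^\infty(\Omega)$. Consider a morphism to $L^2(\Omega)\otimes N'$, where $N'=N'_{d'}$. If $d<d'$, it kills $1\otimes N$ and so is zero. If $d>d'$, its adjoint is zero. If $d=d'$, it maps $1\otimes N$ into $1\otimes N'$ and so has the form $1\otimes t$. Decomposing arbitrary $N$ and $N'$ by degree shows that the functor is fully faithful.

Now let $H\neq0$ be covariant, and let $d$ be least with $H_d\neq0$. Choose a $K$-equivariant partial isometry $\iota:E^{\otimes d}\to H$ with nonzero image $N$. We will show that
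\begin{equation}\label{E:Constant}
D(u,v)=\langle u,v\rangle\qquad\text{for all }u,v\in N.
\end{equation}
Then $F\otimes u\mapsto Fu$ embeds $L^2(\Omega)\otimes N$ isometrically in $H$. The orthogonal complement is again covariant, so Zorn's lemma finishes the proof.

Fix distinct $i_1,\dots,i_r\in I$ and any $a_1,\dots,a_k\in\{1,\dots,s\}$. For $y_j\in\cD$ and $h_j,\varphi_j,\varphi'_j\in\cD_0$, put
\[
\Phi(y;h;\varphi;\varphi')=\Bigl\langle\prod_{j=1}^ry_j(x_{i_j})\prod_{j=1}^k\eta_{a_j}(h_j)\;\iota(\varphi_1\otimes\dots\otimes\varphi_d),\ \iota(\varphi'_1\otimes\dots\otimes\varphi'_d)\Bigr\rangle.
\]
By Lemma~\ref{L:Moments}, this is well defined and bounded in terms of the supremum norms of the $y_j$ and the $L^2$-norms of the other arguments. It is $\fS$-invariant, so $\Phi=\sum c_P\Pi_P$ as in Lemma~\ref{L:Forms}. We claim that if $c_P\neq0$, then no block of $P$ contains both an argument of type $y$ or $h$ and an argument of type $\varphi$ or $\varphi'$. There is nothing to prove if $d=0$, so assume $d\geq1$.

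\emph{Step 1.} No block of such a $P$ contains three or more arguments of types $h,\varphi,\varphi'$. Otherwise, evaluate on test tuples for $P$ and shrink the interval $J_B$ belonging to that block. By \eqref{E:Test} the value is a nonzero constant times $\mu(J_B)$, whereas the bound on $\Phi$ is $O(\mu(J_B)^{3/2})$.

\emph{Step 2.} Let $b_n$ denote either $e_n(x_i)$ or $\eta_a(e_n)$. Then
\begin{equation}\label{E:Weak}
b_n\,\iota(e_n\otimes\varphi_2\otimes\dots\otimes\varphi_d)\longrightarrow0\quad\text{weakly}.
\end{equation}
Indeed, these vectors are bounded by Lemma~\ref{L:Moments}. Take their weak limit along any free ultrafilter. It is multilinear in $\varphi_2,\dots,\varphi_d$. It is also $\fS$-equivariant, because each element of $\fS$ fixes $e_n$ for large $n$. By Lemma~\ref{L:Degree}, the limit has degree at most $d-1$, so it is zero. The same argument applies with $e_n$ in any other tensor position.

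\emph{Step 3.} Suppose $y_1$ and $\varphi_1$ share a block of $P$. In a test tuple for $P$, replace the entries $(y_1,\varphi_1)$ by $(e_ny_1\varphi_1,e_n)$. For large $n$, the value of $\Pi_{P'}$ is unchanged if the two arguments share a block of $P'$, and is zero otherwise. So $\Phi$ takes the value $c_P\prod_B\mu(J_B)$. This value is also the inner product of the vector in \eqref{E:Weak}, for $b_n=e_n(x_{i_1})$, with a vector independent of $n$. Hence $c_P=0$.

\emph{Step 4.} Suppose $h_1$ and $\varphi_1$ share a block of $P$ and $c_P\neq0$. By Steps 1 and 3, in every partition with nonzero coefficient that joins these two arguments, their block contains nothing else. Put $h_1=\varphi_1=e_n$, and fill the other arguments with a test tuple for the remaining blocks of $P$. For large $n$, the value of $\Phi$ is a fixed nonzero multiple of $c_P$. By \eqref{E:Weak}, with $b_n=\eta_{a_1}(e_n)$, it tends to zero. This is a contradiction.

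The other positions are treated in the same way, and complex conjugation exchanges $\varphi$ with $\varphi'$. This proves the claim.

It follows that $\Phi$ is unchanged when $g\in\fS$ is applied to the arguments $\varphi,\varphi'$ alone. Put $D=D(\iota\varphi,\iota\varphi')$ and $F=\prod_jy_j(x_{i_j})$. Then $\EE[(D-g\cdot D)F\mid\eta]$ is orthogonal to every polynomial in the $\eta_a(h)$, $h\in\cD_0$. By Lemma~\ref{L:Moments} it is dominated by a polynomial, so it lies in $L^2$ and must vanish. Varying $F$ gives $g\cdot D=D$. By ergodicity, $D$ is constant. Now \eqref{E:Constant} follows by linearity and continuity.
\end{proof}

\subsection{Fullness}\label{SS:Fullness}
Write $S=S_\omega$, and let $\EE_S$ denote averaging over $S$. Suppose $H$ carries a normal unital representation of $L^\infty(\Omega)^S$ and a compatible continuous representation of $K$. Let $\widetilde H$ be the Hilbert space obtained from the algebraic tensor product $L^\infty(\Omega)\otimes H$ and the positive semidefinite form
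\[
\langle F\otimes u,F'\otimes u'\rangle=\langle\EE_S(F\overline{F'})u,u'\rangle.
\]
It is a covariant representation under the diagonal action of $K$. The group $S$ acts through the first factor and commutes with $K$. Both actions are continuous, since bounded convergence in probability gives strong convergence in a normal representation. Averaging over $S$ shows that $\widetilde H^S=1\otimes H\cong H$.

\begin{theorem}\label{T:Full}
The functor $F_\omega$ is fully faithful. If $F_\omega(N)\cong F_{\omega'}(N')\neq0$, then $\omega=\omega'$.
\end{theorem}

\begin{proof}
Let $H=F_\omega(N)$. Multiplication defines an isometry $\widetilde H\to L^2(\Omega)\otimes N$. We check that it is onto. The $x_i$ are almost surely distinct. Ordering those with equal $\theta_i$ identifies $\Omega$ with $S\times(\Omega/S)$. The functions $(\sigma,z)\mapsto\sigma u$, for $u\in N$, belong to $H$ and span every fiber, as required.

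A $G$-intertwiner $F_\omega(N)\to F_\omega(N')$ commutes with $W$ by Proposition~\ref{P:Extension}, and then with $L^\infty(\Omega)^S$ by Lemma~\ref{L:Generate}. It therefore extends uniquely to an $S$-equivariant morphism $L^2(\Omega)\otimes N\to L^2(\Omega)\otimes N'$ of covariant representations. By Theorem~\ref{T:Imprimitivity}, this is $1\otimes t$ for a unique $(K\times S)$-intertwiner $t$.

If $N\neq0$, the von Neumann algebra generated by $A$ on $F_\omega(N)$ is $L^\infty(\Omega)^S$. By ergodicity, its only $K$-invariant normal state is $\EE$. So the representation determines $\chi_\omega$, and hence $\omega$ by Lemma~\ref{L:Generate}.
\end{proof}

\subsection{Constructing an Invariant State}

\begin{proposition}\label{P:State}
Let $K$ act continuously on a Hilbert space $H\neq0$, normalizing an abelian von Neumann algebra $\cM$ on $H$. Then $\cM$ has a $K$-invariant normal state.
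\end{proposition}

\begin{proof}
Write $\cM=L^\infty(Y)$. The group $K$ acts continuously on the predual $L^1(Y)$. It also acts unitarily on $L=L^2(Y)$, using square roots of Radon--Nikodym derivatives. This action is continuous because $\|\sqrt a-\sqrt b\|_2^2\leq\|a-b\|_1$ for $a,b\geq0$. If $u\in L$ is an invariant unit vector, then $|u|^2$ is the required state. Suppose instead that the lowest degree occurring in $L$ is $d\geq1$. In this proof, an operator is \emph{positive} if it preserves nonnegative functions.

Choose $n$ with $2^n\geq d+3$. The projection onto the $K_n$-fixed vectors is positive, as it lies in the closed convex hull of the operators from $K_n$. The compression of $g\in K$ to these vectors is therefore positive. In degree $j$ it acts through $(b|_{p_nE})^{\otimes j}$, where $b$ is the doubly stochastic matrix $(2^n\mu(J\cap gJ'))_{J,J'}$. Every doubly stochastic matrix arises from some $g$.

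Let $O$ be a rotation of the real space underlying $p_nE$. For small $\varepsilon>0$, the matrix acting as $1$ on constants and as $\varepsilon O$ on $p_nE$ is doubly stochastic. Divide the corresponding compression by $\varepsilon^d$ and let $\varepsilon\to0$. The limit is the positive operator $\rho(O)Q$. Here $Q$ is the projection onto $L'=(L_d)^{K_n}$, and $\rho$ is the natural action of $SO(2^n-1)$ on $L'$. The space $L'$ is a nonzero sum of modules $(p_nE)^\lambda$ with $|\lambda|=d$.

Taking $O=1$ shows that $Q$ is positive. For real $u\in L'$ we get $|u|\leq Q|u|$, and comparing norms gives equality. Thus $L'$ is a closed sublattice of $L$, and so is itself an $L^2$-space. The $\rho(O)$ are positive unitaries of this space, so they are induced by automorphisms of its measure algebra. A nontrivial automorphism moves some set of positive measure off itself. Hence either $\rho(O)=1$ or $\|\rho(O)-1\|\geq\sqrt2$.

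But $\|\rho(O)-1\|\leq d\|O-1\|$, and $SO(2^n-1)$ is connected. So $\rho$ is trivial. The normal closure $SL_{2^n-1}(\C)$ of this group then acts trivially on some $(p_nE)^\lambda$. This is impossible for $0<|\lambda|<2^n-1$.
\end{proof}

\subsection{Recovering the Parameters}
Let $\pi$ be a continuous factor representation of $G$ on $H\neq0$, extended to $W$. Put $\cM=\pi(A)''$. A $K$-invariant element of $\cM$ is central in $\pi(W)''=\pi(G)''$, hence scalar. Let $\tau$ be an invariant normal state on $\cM$, given by Proposition~\ref{P:State}. Its support is invariant, so $\tau$ is faithful. Write $\cM=L^\infty(Y,\tau)$ and $\chi(f)=\tau(\pi(f))$.

The next result is a version of Kallenberg's theorem \cite{Kallenberg} for $T$-valued processes. The proof uses H\'ajek's coupling \cite{Hajek} of sampling with and without replacement.

\begin{proposition}\label{P:Parameters}
There is a parameter $\omega$ with $\chi=\chi_\omega$.
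\end{proposition}

\begin{proof}
By continuity it suffices to consider dyadic step functions $f\in A$. They form a countable group, so almost every point of $Y$ defines a character of it. For an interval $J$ of level $n$, let $\zeta_J:Y\to T$ be given by $\zeta_J(\gamma)=\pi(\gamma1_J)$. Reverse martingale convergence and ergodicity give
\begin{equation}\label{E:Average}
a_n(f):=\frac1{|\fS_n|}\sum_{g\in\fS_n}\pi(gf)\longrightarrow\chi(f)\quad\text{almost surely}.
\end{equation}

We first bound the $\zeta_J$. Fix a generator $\gamma$ and $\varepsilon>0$. Choose $0<p<1/2$ such that $|1-\chi(\gamma1_U)|<\varepsilon$ whenever $\mu(U)\leq2p$. Form $U$ by including each interval of level $n$ independently with probability $p$. Averaging over $U$ gives, for large $n$,
\[
\operatorname{Re}\tau\Bigl(\prod_J\bigl(1-p+p\zeta_J(\gamma)\bigr)\Bigr)\geq1-2\varepsilon.
\]
The product has modulus at most one, so it has modulus at least $1/2$ with probability at least $1-4\varepsilon$. For $|z|=1$ we have $|1-p+pz|^2=1-p(1-p)|1-z|^2$. Applying this to all the generators, with $\varepsilon$ small, we find a constant $C$ such that
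\begin{equation}\label{E:Tight}
\sum_J|\zeta_J|^2\leq C
\end{equation}
with probability at least $1/2$ for every large $n$. Fix a point of $Y$ at which \eqref{E:Average} holds for all dyadic $f$ and \eqref{E:Tight} holds for infinitely many $n$. From now on we pass freely to subsequences of these $n$.

List the values $\zeta_J$ as $\zeta_{n,1},\dots,\zeta_{n,2^n}$ in order of decreasing size, so that $|\zeta_{n,j}|^2\leq C/j$. Put
\[
c_{n,j}=\ell(\zeta_{n,j}),\qquad\alpha_n=\sum_jc_{n,j},\qquad b_{n,j}=c_{n,j}-2^{-n}\alpha_n,\qquad\kappa_{n,j}=\zeta_{n,j}e^{-\ii c_{n,j}}.
\]
Then $\sum_jb_{n,j}=0$, the sums $\sum_j|b_{n,j}|^2$ are bounded, and $2^{-n}\alpha_n=O(2^{-n/2})$. In particular $|b_{n,j}|=O(j^{-1/2})$. There is an $r$, independent of $n$, with $\kappa_{n,j}=1$ for $j>r$. We may assume that $\zeta_{n,j}\to\theta_j$ for each $j$, and that
\[
\sum_jb_{n,j}^2\longrightarrow q+\sum_j\ell(\theta_j)^2
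\]
as quadratic forms. By Fatou's lemma, $\sum|\theta_j|^2<\infty$ and $q\geq0$. Let $m$ count the $\theta_j$ different from $1$.

Let $x_1,\dots,x_{2^n}$ be independent uniform points of $[0,1)$. If $x_j$ is the $k$th smallest, let $x'_j=(k-1)2^{-n}$. The $x'_j$ enumerate the intervals of level $n$ in uniformly random order. So for large $n$,
\[
a_n(f)=e^{\ii\langle\alpha_n,\bar f\rangle}\;\EE\Bigl[\prod_{j\leq r}\kappa_{n,j}(f(x'_j))\;\exp\Bigl(\ii\sum_j\langle b_{n,j},f(x'_j)-\bar f\rangle\Bigr)\Bigr].
\]
The differences $f(x'_j)-f(x_j)$ are exchangeable and bounded, and each is nonzero with probability tending to zero. For real exchangeable variables $z_j$ and scalars $b_j$ with sum zero,
\[
\EE\Bigl(\sum_jb_jz_j\Bigr)^2=\bigl(\EE z_1^2-\EE z_1z_2\bigr)\sum_jb_j^2.
\]
Applying this coordinatewise shows that we may replace $x'_j$ by $x_j$ with error $o(1)$. The expectation then becomes
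\[
\prod_j\int\kappa_{n,j}(f)\,e^{\ii\langle b_{n,j},f-\bar f\rangle}\,d\mu.
\]
For fixed $j$, the factor tends to $e^{-\ii\langle\ell(\theta_j),\bar f\rangle}\int\theta_j(f)\,d\mu$. For $j>r$, it equals $1-\frac12\int\langle b_{n,j},f-\bar f\rangle^2d\mu+O(|b_{n,j}|^3)$, and the errors are uniformly summable. Hence the product tends to $\chi_{(0,q,m)}(f)$.

We may also assume that $e^{\ii\langle\alpha_n,\cdot\rangle}$ converges pointwise to a character $\beta$ of the countable group of means $\bar f$. Then $\chi(f)=\beta(\bar f)\chi_{(0,q,m)}(f)$. Taking $f=\gamma1_{[0,t)}$ shows that $\beta(t\gamma)\to1$ as $t\to0$ through dyadic numbers. Therefore $\beta=e^{\ii\langle\alpha,\cdot\rangle}$ for some $\alpha\in V$, and $\chi=\chi_{(\alpha,q,m)}$ by \eqref{E:Chi}.
\end{proof}

\subsection{Essential Surjectivity}

\begin{theorem}\label{T:Surjective}
Every continuous factor representation of $G$ is isomorphic to some $F_\omega(N)$.
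\end{theorem}

\begin{proof}
Keep the notation of the previous section, and take $\omega$ from Proposition~\ref{P:Parameters}. The assignment $\pi(f)\mapsto\xi(f)$ matches two faithful normal states. By Lemma~\ref{L:Generate}, it extends to a $K$-equivariant isomorphism $\cM\cong L^\infty(\Omega)^S$.

Form $\widetilde H$ as in Section~\ref{SS:Fullness}. By Theorem~\ref{T:Imprimitivity}, $\widetilde H\cong L^2(\Omega)\otimes N$ for a continuous representation $N$ of $K$. For $\sigma\in S$, compose its action on $\widetilde H$ with $\sigma^{-1}\otimes1$. The result commutes with $L^\infty(\Omega)$ and $K$, so the same theorem shows that it acts only on $N$. This gives a continuous action of $S$ on $N$ that commutes with $K$, and for which the action on $\widetilde H$ is diagonal. Thus
\[
H\cong\widetilde H^S\cong(L^2(\Omega)\otimes N)^S=F_\omega(N).
\]
These isomorphisms respect the actions of both $A$ and $K$.
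\end{proof}

\subsection{Main Theorem}
A continuous irreducible representation of the profinite group $S_\omega$ factors through a finite subproduct. These representations are therefore the tensor products $[\nu]$ of the Specht modules for partitions $\nu(\theta)$ of $m(\theta)$, where all but finitely many $\nu(\theta)$ have at most one row.

\begin{theorem}\label{T:Main}
The representations $F_\omega(E^\lambda\otimes[\nu])$ are irreducible and pairwise inequivalent. Every continuous factor representation of $G$ is a multiple of one of them. In particular, they form the unitary dual of $G$, and $G$ is of type~I.
\end{theorem}

\begin{proof}
By Theorem~\ref{T:Neretin} and the compactness of $S_\omega$, each continuous representation of $K\times S_\omega$ is a direct sum of the pairwise inequivalent irreducibles $E^\lambda\otimes[\nu]$. Now apply Theorems~\ref{T:Full} and~\ref{T:Surjective}.
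\end{proof}

\subsection{Some Consequences}

\begin{corollary}
The irreducible representation labelled by $(\omega,\lambda,\nu)$ descends to the identity component of the volume-preserving diffeomorphism group of $M$ if and only if
\[
e^{\ii\langle\alpha,\gamma\rangle}\prod_{i\in I}\theta_i(\gamma)e^{-\ii\langle\ell(\theta_i),\gamma\rangle}=1\qquad\text{for all }\gamma\in G\cap\Gamma.
\]
\end{corollary}

\begin{proof}
The deck transformation $\gamma$ is a constant function in $A$. By \eqref{E:Xi}, it acts by the displayed scalar.
\end{proof}

Only finitely many factors in this product differ from $1$. For a torus, $G\cap\Gamma=\Gamma$.

\begin{corollary}
Theorem~\ref{T:Main} holds for every group $G'$ with $G\subseteq G'\subseteq W$, in its mean square topology. In particular, it holds for the group of lifted measure-preserving isotopies by homeomorphisms.
\end{corollary}

\begin{proof}
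By Lemma~\ref{L:Approximation}, a continuous representation of $G'$ agrees with the extension of its restriction to $G$, and has the same commutant. Each $F_\omega(N)$ is continuous on all of $W$.
\end{proof}

\begin{corollary}
The normalized spherical functions of the irreducible continuous representations of $W$ that have a nonzero $K$-fixed vector are exactly the functions $fg\mapsto\chi_\omega(f)$.
\end{corollary}

\begin{proof}
By \eqref{E:Chaos}, $F_\omega(N)^K=1\otimes N^{K\times S_\omega}$.
\end{proof}

\subsection{The Hypothesis on the Fundamental Group}\label{SS:Sharpness}
The groups $G$ and $W$ make sense for arbitrary $\Gamma$, and so does the part of Lemma~\ref{L:Approximation} that concerns swaps. The following example shows that the type~I property requires a restriction on $\Gamma$.

\begin{example}\label{Ex:NotTypeI}
Suppose $\Gamma$ is not virtually abelian. By Thoma's theorem \cite{Thoma}, it has a factor representation $(\rho,N)$ that is not of type~I. Such a representation has no nonzero invariant vectors. The group $W$ acts on $L^2(X)\otimes N$, the space of sections of the associated flat bundle. This action is continuous in the mean square topology.

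Let $\mathcal R$ be the von Neumann algebra generated by $G$. It contains the swaps. So it contains $K$, as well as the operators acting by $\rho(\gamma)$ on $U$ and by $\rho(\gamma)^{-1}$ on $U'$, for disjoint sets $U,U'$ of equal measure. The common fixed space of the latter operators is $L^2(X\setminus(U\cup U'))\otimes N$. Hence $\mathcal R$ contains $L^\infty(X)\otimes1$, which together with $K$ generates $B(L^2(X))\otimes1$. It follows that
\[
\mathcal R=B(L^2(X))\mathbin{\overline\otimes}\rho(\Gamma)'',
\]
a factor that is not of type~I.
\end{example}

\begin{thebibliography}{99}

\bibitem{Araki} H. Araki, \emph{Factorizable representation of current algebra}, Publ. Res. Inst. Math. Sci. \textbf{5} (1969/70), 361--422.

\bibitem{BG} Y. Brenier and W. Gangbo, \emph{$L^p$ approximation of maps by diffeomorphisms}, Calc. Var. Partial Differential Equations \textbf{16} (2003), 147--164.

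\bibitem{GMS} G. A. Goldin, R. Menikoff and D. H. Sharp, \emph{Particle statistics from induced representations of a local current group}, J. Math. Phys. \textbf{21} (1980), 650--664.

\bibitem{GK} L. Grimley and J. R. Kujawa, \emph{Schur--Weyl equivalences for wreath product superalgebras}, arXiv preprint, 2025.

\bibitem{Hajek} J. H\'ajek, \emph{Some extensions of the Wald--Wolfowitz--Noether theorem}, Ann. Math. Statist. \textbf{32} (1961), 506--523.

\bibitem{Ismagilov} R. S. Ismagilov, \emph{Imbedding of a group of measure-preserving diffeomorphisms into a semidirect product, and its unitary representations}, Mat. Sb. \textbf{113} (1980).

\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{Kallenberg} O. Kallenberg, \emph{Canonical representations and convergence criteria for processes with interchangeable increments}, Z. Wahrscheinlichkeitstheorie Verw. Gebiete \textbf{27} (1973), 23--36.

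\bibitem{Neretin} Yu. A. Neretin, \emph{Categories of bistochastic measures, and representations of some infinite-dimensional groups}, Mat. Sb. \textbf{183} (1992), no. 2, 52--76.

\bibitem{NeretinBook} Yu. A. Neretin, \emph{Categories of Symmetries and Infinite-Dimensional Groups}, Oxford University Press, 1996.

\bibitem{Olshanski} G. I. Olshanski, \emph{Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe}, in Representation of Lie Groups and Related Topics, Gordon and Breach, 1990, 269--463.

\bibitem{Ryzhikov} V. V. Ryzhikov, \emph{Factorization of an automorphism of a complete Boolean algebra into a product of three involutions}, Math. Notes \textbf{54} (1993).

\bibitem{Shnirelman} A. I. Shnirelman, \emph{The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Mat. Sb. \textbf{128} (1985), 82--109.

\bibitem{Thoma} E. Thoma, \emph{Eine Charakterisierung diskreter Gruppen vom Typ I}, Invent. Math. \textbf{6} (1968), 190--196.

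\bibitem{VGG} A. M. Vershik, I. M. Gelfand and M. I. Graev, \emph{Representations of the group of diffeomorphisms}, Russian Math. Surveys \textbf{30} (1975), no. 6, 1--50.

\end{thebibliography}

\end{document}
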